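# Quasi-polynomial hitting sets for multilinear circuits of depth three and four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every field, we construct explicit hitting sets of size $n^{O(\log k)}$ for $n$-variate multilinear depth-3 circuits of top fan-in $k$. For multilinear depth-4 circuits of top fan-in $k$ and size $s$, we obtain size $n^{O(\log n\log k\log s)}$. For unbounded top fan-in, only subexponential bounds were known in both models. The depth-3 result proves the rank-concentration conjecture of Agrawal, Gurjar, Korwar and Saxena. The same method gives hitting sets for sums of $c$ multilinear read-once oblivious branching programs, with an exponent nearly linear in $c$ instead of exponential in $c$.

## 1. Introduction

A *hitting set* for a class of polynomials is a set of points on which no nonzero member of the class vanishes identically. An explicit hitting set gives a deterministic black-box identity test. Throughout, $\mathbb F$ is any field and $n,k,s,c,W\ge2$.

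A *multilinear depth-4 circuit* of top fan-in $k$ is an expression
$$
f=\sum_{i=1}^k T_i,\qquad T_i=\prod_j h_{ij}. \tag{1}
$$
For each $i$, sets $X_{i1},X_{i2},\dots$ partition $[n]$, and $h_{ij}$ is a multilinear polynomial in the variables indexed by $X_{ij}$. It need not depend on all of them. The $k$ partitions are unrelated and unknown. The *size* $s$ is the total number of monomials in the $h_{ij}$. The circuit has *depth three* if every $h_{ij}$ has degree at most one.

A *multilinear read-once oblivious branching program* (ROABP) of width $W$ computes
$$
\alpha^{\mathsf T}\prod_{j=1}^n\bigl(P_j+x_{\pi(j)}Q_j\bigr)\,\beta,
$$
where $P_j,Q_j$ are $W\times W$ matrices, $\alpha,\beta$ are vectors, and $\pi$ is a permutation.

### Previous results

- **Related partitions.** Agrawal, Saha and Saxena [3] gave quasi-polynomial hitting sets at depth three when all the partitions coincide. Agrawal, Gurjar, Korwar and Saxena [1] obtained size $n^{O(\delta\log k)}$ when the partitions have "distance" $\delta$, which in general can be of order $n$. They conjectured that an efficient shift gives low-support rank concentration for every multilinear depth-3 circuit.
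- **Small top fan-in.** Shpilka and Volkovich [14] obtained size $n^{O(k)}$ at depth three. Saraf and Volkovich [13] obtained $(ns)^{O(k^3)}$ at depth four.
- **Unbounded top fan-in.** For polynomial-size circuits of depth three or four, Oliveira, Shpilka and Volk [12] obtained size $\exp(\tilde O(n^{2/3}))$. In characteristic zero, the lower bounds of Limaye, Srinivasan and Tavenas give $\exp(n^\varepsilon)$ for every $\varepsilon>0$ at any constant depth [10, 4]. Using the permanent lower bounds announced in November 2026, Goel [6] obtains time $\exp(\exp(O(\sqrt{\log s}\log\log s)))$ for general low-degree integer circuits. None of these bounds is quasi-polynomial.
- **Sums of ROABPs.** For sums of $c$ ROABPs in different orders, Gurjar, Korwar, Saxena and Thierauf [7] obtained size $(nW)^{O(c\,2^c\log(nW))}$.

### New results

For a weight vector $w\in\mathbb Z_{>0}^n$, write $w(S)=\sum_{u\in S}w_u$ and $t^w=(t^{w_1},\dots,t^{w_n})$. Call $w$

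- *$D$-separating* if $w(S)\ne w(S')$ whenever $0<|S\triangle S'|\le D$;
- *graded* if $w(S)<w(S')$ whenever $|S|<|S'|$.

Lemma 4 gives explicit graded $D$-separating weights with $w([n])=n^{O(D)}$. The size bounds below refer to those weights. Let $\Gamma$ be any set of $w([n])+1$ elements of $\mathbb F$, or of an extension field if $\mathbb F$ is too small.

**Theorem 1 (depth three).** Let $m=\lceil400\ln(2k)\rceil$, and let $w$ be $17m$-separating.

(a) For $A\subseteq[n]$ with $|A|<m$ and $\tau\in\Gamma$, take the point with $x_u=0$ for $u\in A$ and $x_u=\tau^{w_u}$ for $u\notin A$. These $n^{O(\log k)}$ points form a hitting set for multilinear depth-3 circuits of top fan-in $k$.

(b) For every such circuit, the vector polynomial $(T_1,\dots,T_k)(x+t^w)$ is $m$-concentrated: its coefficient vectors of degree less than $m$ span all its coefficient vectors over $\mathbb F(t)$.

Part (b) proves the conjecture of [1], using the same type of shift as that paper. The order $\log k$ in (b) is optimal, as one sees by taking the $T_i$ to be all multilinear monomials in $\lfloor\log_2k\rfloor$ variables.

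For the other results, put $L=\lfloor\log_2n\rfloor+1$ and
$$
\mathcal H_w=\Bigl\{\bigl(1+\tau_1^{w_u}+\dots+\tau_L^{w_u}\bigr)_{u\in[n]}\ :\ \tau_1,\dots,\tau_L\in\Gamma\Bigr\}.
$$

**Theorem 2 (depth four).** There is an explicit $D=O(\log k\log s)$ such that, for graded $D$-separating $w$, the set $\mathcal H_w$ hits all multilinear depth-4 circuits of top fan-in $k$ and size $s$. Its size is $n^{O(\log n\log k\log s)}$.

**Theorem 3 (sums of ROABPs).** There is an explicit $D=O(c\log c\,\log^2(cW))$ such that, for graded $D$-separating $w$, the set $\mathcal H_w$ hits all sums of $c$ multilinear ROABPs of width $W$, in arbitrary unknown orders. Its size is $n^{O(c\log c\,\log^2(cW)\log n)}$.

For polynomial-size circuits, this gives size $n^{O(\log n)}$ at depth three and $n^{O(\log^3n)}$ at depth four. To my knowledge, no quasi-polynomial test was known for either class, even in the white-box setting. For polynomial width, Theorem 3 is quasi-polynomial for polylogarithmically many summands, whereas the bound of [7] requires $c=O(\log\log n)$.

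### The idea

The minimum-weight monomials of $f$ all have the same weight, so they form a code of distance greater than $D$. If $f$ vanishes to high order at $t^w$, this code shatters a large set $A$ of coordinates. We then differentiate with respect to variables *outside* $A$, and treat all those variables as scalars.

Because the code has large distance, a sparse random subset of a codeword identifies it. Differentiating along such subsets gives about $2^{|A|}$ linearly independent polynomials. On the other hand, the same derivatives either kill a product gate or leave most of its factors that meet $A$ unchanged. They therefore lie in a much smaller space, a contradiction.

Several ingredients come from earlier work: shifts and concentration [3], their analysis through minimum-weight monomials [2, 7], and the use of several rounds of weights [2, 5]. The partial derivative method is due to Nisan and Wigderson [11]. Leading monomials at large Hamming distance were used to bound derivative spaces from below in, for example, [9].

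## 2. Weights, initial forms and derivatives

We work over an arbitrary field $K$ and identify a variable with its index. Write $x^S=\prod_{u\in S}x_u$ and $\partial_V=\prod_{v\in V}\partial/\partial x_v$. For $f\ne0$, the *multiplicity* $\operatorname{mult}_af$ is the least degree of a monomial of $f(a+x)$. Let $\mathbf 1$ be the all-ones point.

Given a multilinear $f$ and a set $A$, let $z$ denote the variables outside $A$, and write
$$
f=\sum_{U\subseteq A}x^Uf_U(z).
$$
The sets $U$ with $f_U\neq0$ are the *traces* of $f$ on $A$. We say that $f$ *shatters* $A$ if every subset of $A$ is a trace. It then shatters every subset of $A$ too.

A *$p$-random subset* contains each element independently with probability $p$. We use Hoeffding's inequality [8]: a sum of $m$ independent $\{0,1\}$-variables exceeds its mean by at least $\varepsilon m$ with probability at most $e^{-2\varepsilon^2m}$. The same bound holds for the lower tail and for sampling without replacement.

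**Lemma 4.** For every integer $D\ge1$ there is an explicit graded $D$-separating $w$ with $w([n])=n^{O(D)}$.

*Proof.* Take a prime $q$ with $n<q\le2n$. Put $B=nq$ and
$$
w_u=B^D+\sum_{j=0}^{D-1}(u^j\bmod q)\,B^j .
$$
No carries occur when $w(S)$ is computed in base $B$. The top digit is $|S|$, so $w$ is graded.

If $w(S)=w(S')$, then $\sum_{u\in S}u^j\equiv\sum_{u\in S'}u^j\pmod q$ for $0\le j<D$. Any $D$ or fewer of the vectors $(1,u,\dots,u^{D-1})$ are linearly independent over $\mathbb F_q$. Hence $S=S'$ or $|S\triangle S'|>D$. ∎

The *initial form* $\operatorname{in}_wf$ of $f\neq0$ is the sum of its terms of least weight. If that weight is $e$, then
$$
t^{-e}f(t^{w_1}x_1,\dots,t^{w_n}x_n)\equiv\operatorname{in}_wf\pmod t. \tag{2}
$$

**Lemma 5.** Let $f,g$ be nonzero multilinear polynomials.

(i) The polynomial $g$ shatters a set $A$ of size $\operatorname{mult}_{\mathbf 1}g$, and it is nonzero at the point that is $0$ on $A$ and $1$ elsewhere.

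(ii) Over $K(t)$, we have $\operatorname{mult}_{t^w}f\le\operatorname{mult}_{\mathbf 1}(\operatorname{in}_wf)$.

*Proof.* (i) Let $\gamma x^A$ be a nonzero term of least degree in $g(\mathbf 1+x)$. Setting the variables outside $A$ to zero leaves only this term. So setting them to one in $g$ leaves $\gamma\prod_{u\in A}(x_u-1)$. Thus $g_U(\mathbf 1)=\pm\gamma\ne0$ for every $U\subseteq A$. The case $U=\emptyset$ gives the second claim.

(ii) Suppose $x^A$ occurs in $(\operatorname{in}_wf)(\mathbf 1+x)$. By (2), its coefficient in $f(t^{w_1}(1+x_1),\dots,t^{w_n}(1+x_n))$ is nonzero. That coefficient is $t^{w(A)}$ times the coefficient of $x^A$ in $f(t^w+x)$. ∎

Order all monomials by weight, breaking ties lexicographically. This total order is compatible with multiplication. For a trace $U$ of $f$ on $A$, let $z^{C_U}$ be the **least monomial of $f_U$**.

If $U$ is a trace of $\operatorname{in}_wf$, then $x^Uz^{C_U}$ is a monomial of $\operatorname{in}_wf$. All these monomials have the same weight. So for $D$-separating $w$, distinct traces $U,U'$ of $\operatorname{in}_wf$ satisfy
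$$
|U\triangle U'|+|C_U\triangle C_{U'}|>D. \tag{3}
$$

Let $\mathcal U$ be a family of traces of $f$ on $A$. A set $V\subseteq C_U$ *identifies $U$ in $\mathcal U$* if
$$
V\not\subseteq C_{U'}\quad\text{for all }U'\in\mathcal U\setminus\{U\}\text{ with }|C_{U'}|\le|C_U|.
$$
It then also identifies $U$ in every subfamily containing $U$.

**Lemma 6.**

(i) If $V_U$ identifies $U$ in $\mathcal U$ for every $U\in\mathcal U$, then the polynomials $\partial_{V_U}f$, for $U\in\mathcal U$, are linearly independent over the field $K(z)$.

(ii) Suppose $|C_U\triangle C_{U'}|\ge\Delta$ for all distinct $U,U'\in\mathcal U$. Then a $p$-random subset of $C_U$ fails to identify $U$ with probability at most $|\mathcal U|\,e^{-p\Delta/2}$.

*Proof.* (i) Consider the $\mathcal U\times\mathcal U$ matrix
$$
N_{U,U'}=z^{V_U}\,\partial_{V_U}f_{U'} .
$$
Row $U$ lists the coefficients of the monomials $x^{U'}$ in $z^{V_U}\partial_{V_U}f$. It therefore suffices to show that $\det N\neq0$.

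The entry $N_{U,U'}$ is the sum of those terms of $f_{U'}$ whose monomials contain $V_U$. So every monomial in column $U'$ is at least $z^{C_{U'}}$ in our order. Let $\gamma_{U'}\ne0$ be the coefficient of $z^{C_{U'}}$ in $f_{U'}$. The coefficient of $\prod_{U'}z^{C_{U'}}$ in $\det N$ is then
$$
\Bigl(\prod_{U'}\gamma_{U'}\Bigr)\det\bigl(1[V_U\subseteq C_{U'}]\bigr)_{U,U'} .
$$
The last matrix has ones on its diagonal, and an off-diagonal entry can be nonzero only if $|C_{U'}|>|C_U|$. It is triangular when $\mathcal U$ is sorted by $|C_U|$, so its determinant is $1$.

(ii) If $U'\ne U$ and $|C_{U'}|\le|C_U|$, then $|C_U\setminus C_{U'}|\ge\Delta/2$. A $p$-random subset of $C_U$ misses this difference with probability at most $e^{-p\Delta/2}$. Take a union bound over $U'$. ∎

## 3. Depth three

Let $m$ and $w$ be as in Theorem 1. Note that $e^{-m/200}\le1/(4k^2)$.

**Proposition 7.** Let $f\ne0$ have a multilinear depth-3 circuit of top fan-in at most $k$. Then $\operatorname{in}_wf$ has at most $2^m/(4k)$ traces on any set $A$ of size $m$.

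*Proof.* Let $\mathcal U$ be the family of these traces. In the notation of (1), put
$$
J_i=\{j:X_{ij}\cap A\ne\emptyset\},
$$
so that $|J_i|\le m$. Let $E$ be the $K(z)$-span of the polynomials
$$
\prod_{j\in J_i\setminus J}h_{ij}\qquad(i\in[k],\ J\subseteq J_i,\ |J|\le0.45m).
$$
By Hoeffding's inequality, an $m$-element set has at most $2^me^{-m/200}$ subsets of size at most $0.45m$. Hence
$$
\dim E\le k\,2^me^{-m/200}\le2^m/(4k).
$$
By Lemma 6(i), it suffices to find, for each $U\in\mathcal U$, a set $V$ that identifies $U$ and satisfies $\partial_Vf\in E$.

Let $V$ be a $\frac18$-random subset of $C_U$. By (3), Lemma 6(ii) applies with $\Delta=16m$. So $V$ fails to identify $U$ with probability at most $2^me^{-m}<1/2$.

If $X_{ij}$ contains $d$ elements of $C_U$, it contains *exactly one* element of $V$ with probability
$$
\frac d8\Bigl(\frac78\Bigr)^{d-1}\le\Bigl(\frac78\Bigr)^7<0.4 .
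$$
The maximum is attained at $d=7$ and $d=8$. For fixed $i$ these events are independent, because the sets $X_{ij}$ are disjoint. So the probability that more than $0.45m$ indices $j\in J_i$ have $|X_{ij}\cap V|=1$ is at most $e^{-m/200}$. The probability that this happens for some $i$ is at most $1/(4k)$.

We can therefore fix a set $V$ that identifies $U$ and for which this happens for no $i$. Consider a product $T_i$.

- If some $X_{ij}$ contains two elements of $V$, then $\partial_VT_i=0$, since $h_{ij}$ has degree at most one.
- Otherwise, $\partial_V$ replaces each factor whose variable set meets $V$ by a constant. At most $0.45m$ of these factors have $j\in J_i$. The factors with $j\notin J_i$ lie in $K[z]$. Hence $\partial_VT_i\in E$.

Thus $\partial_Vf\in E$. ∎

**Proof of Theorem 1(a).** Let $f\ne0$, and let $A$ be the set given by Lemma 5(i) for $g=\operatorname{in}_wf$. By Proposition 7, $g$ shatters no set of size $m$, so $|A|<m$.

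Substitute $x_u=0$ for $u\in A$ and $x_u=t^{w_u}$ for $u\notin A$ into $f$. By (2) and Lemma 5(i), the resulting polynomial in $t$ is nonzero. Its degree is at most $w([n])$, so it is nonzero at some $\tau\in\Gamma$. ∎

**Proof of Theorem 1(b).** By Gaussian elimination, the $\mathbb F$-span of $T_1,\dots,T_k$ has a basis $f_1,\dots,f_r$ with distinct least monomials. The initial forms $g_j=\operatorname{in}_wf_j$ have the same least monomials, so they are linearly independent. Let $e_j$ be the weight of $g_j$.

Take any nontrivial combination $g=\sum_j\lambda_jg_j$ and group its summands by weight. There are at most $k$ groups. Each nonzero group is the initial form of the corresponding combination of the $f_j$, which has a depth-3 circuit of top fan-in at most $k$. By Proposition 7, $g$ has at most $2^m/4$ traces on any set of size $m$. Lemma 5(i) gives $\operatorname{mult}_{\mathbf 1}g<m$.

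It follows that the coefficients of degree less than $m$ of the polynomials $g_j(\mathbf 1+x)$ form a matrix of rank $r$. By (2), this matrix is the value at $t=0$ of the corresponding matrix for
$$
t^{-e_j}f_j\bigl(t^{w_1}(1+x_1),\dots,t^{w_n}(1+x_n)\bigr),\qquad j\in[r].
$$
The latter matrix therefore has rank $r$ over $\mathbb F(t)$. Rescaling its rows and columns gives the corresponding matrix for the $f_j(x+t^w)$. So the coefficient vectors of degree less than $m$ in $(T_1,\dots,T_k)(x+t^w)$ have rank $r$, which is the rank of all its coefficient vectors. ∎

## 4. Large shattered sets

Proposition 7 fails at depth four. A single product of many variable-disjoint binomials, each with two monomials of equal weight, is its own initial form and shatters a large set. In that example, however, the shattered set is much smaller than the degree. We will rule out shattered sets whose size is comparable to the degree. This section gives the argument common to Theorems 2 and 3.

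Let $F=\sum_{U\subseteq I}x^UF_U(z)$ be multilinear, where $z$ now denotes the variables outside $I$. For $A\subseteq I$ and $Y\subseteq I\setminus A$, put
$$
F^{A,Y}=\sum_{U\subseteq A}x^UF_{U\cup Y}(z).
$$
This is the coefficient of $x^Y$ when $F$ is viewed as a polynomial in the variables of $I\setminus A$.

A *test* consists of a set $A\subseteq I$ and, for each $Y\subseteq I\setminus A$, a $K(z)$-subspace $E_Y\subseteq K(z)[x_u:u\in A]$ of dimension at most $2^{|A|-1}$.

Call $F$ *$(M,\lambda)$-local on $I$* if there is a finitely supported distribution on tests with $|A|\le M$ that has the following property. For every set $V$ of at most $\lambda$ of the variables $z$,
$$
\Pr_{\text{test}}\bigl[\ \partial_VF^{A,Y}\in E_Y\text{ for all }Y\ \bigr]\ge\tfrac78 .
$$

**Lemma 8.** Let $\mu,M\ge1$, $0<p\le1$ and $D\ge9M/p$. Suppose that $F$ shatters $I$. Suppose also that the least monomials $z^{C_U}$ of the $F_U$ satisfy $|C_U|\le\mu$, and satisfy (3) for all distinct $U,U'\subseteq I$. Then $F$ is not $(M,8p\mu)$-local on $I$.

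*Proof.* Suppose it is. Choose $U\subseteq I$ uniformly, and let $V$ be a $p$-random subset of $C_U$. Independently choose a test, and put $Y=U\setminus A$. Each of the following events has probability at most $1/8$.

1. $|V|>8p\mu$. This is Markov's inequality.
2. $|V|\le8p\mu$ and $\partial_VF^{A,Y}\notin E_Y$. This follows from locality, after conditioning on $(U,V)$.
3. $V$ fails to identify $U\cap A$ among the $2^{|A|}$ traces of $F^{A,Y}$ on $A$. To see this, condition on $U$ and the test. By (3), Lemma 6(ii) applies with $\Delta=D-M\ge8M/p$, and gives the bound $2^Me^{-4M}<1/8$.

So with probability at least $5/8$, the set $V$ identifies $U\cap A$ and $\partial_VF^{A,Y}\in E_Y$. Fix a test and a value of $Y$ for which this has conditional probability at least $5/8$.

Under this conditioning, $U\cap A$ is uniform among the subsets of $A$. Hence more than half of those subsets have an identifying set $V$ with $\partial_VF^{A,Y}\in E_Y$. Lemma 6(i), applied to this subfamily, gives $\dim E_Y>2^{|A|-1}$, a contradiction. ∎

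## 5. Halving the multiplicity

For depth-4 circuits, set
$$
b=\lceil\log_{3/2}(10s)\rceil,\qquad M=\lceil128\ln(8k)\rceil,\qquad p=\frac1{1536\,b}.
$$
For sums of ROABPs, set
$$
r=\lceil\log_2(8c)\rceil,\qquad\ell=\lceil\log_2(2crW^2)\rceil,\qquad M=cr\ell,\qquad p=\frac1{64\,\ell}.
$$
In both cases let $D=9M/p$. These are the values of $D$ in Theorems 2 and 3.

**Proposition 9.** Let $f\ne0$ belong to one of these two classes over a field $K$. Let $w$ be graded and $D$-separating, and let $a\in K^n$ have no zero coordinate. Then, over $K(t)$,
$$
\operatorname{mult}_{a+t^w}f\le\tfrac12\operatorname{mult}_af .
$$

**Proof of Theorems 2 and 3, assuming Proposition 9.** Put $a^{(0)}=\mathbf 1$ and $a^{(j)}=a^{(j-1)}+t_j^w$, where $t_1,\dots,t_L$ are independent indeterminates. None of these points has a zero coordinate. Apply the proposition over $\mathbb F(t_1,\dots,t_{j-1})$ for $j=1,\dots,L$. For $f\neq 0$ this gives
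$$
\operatorname{mult}_{a^{(L)}}f\le n/2^L<1 .
$$
So $f(a^{(L)})$ is a nonzero polynomial in $t_1,\dots,t_L$. Its degree in each variable is at most $w([n])<|\Gamma|$, so it is nonzero somewhere on $\Gamma^L$. With the weights of Lemma 4, $|\Gamma|^L=n^{O(D\log n)}$. ∎

**Proof of Proposition 9.** Put $F(x)=f(a+x)$, $\mu=\operatorname{mult}_af$ and $g=\operatorname{in}_wF$. Since $w$ is graded, every monomial of $g$ has degree $\mu$.

Suppose the conclusion fails. By Lemma 5, $g$ shatters a set $I_0$ of size $\nu>\mu/2$. In particular $g$ has at least two monomials. They differ in more than $D$ variables, so $2\mu>D$. Thus
$$
\nu>\mu/2>D/4. \tag{4}
$$
Let $z$ be the variables outside $I_0$. Write $F=\sum_{U\subseteq I_0}x^UF_U(z)$, and let $z^{C_U}$ be the least monomial of $F_U$. Every $x^Uz^{C_U}$ is a monomial of $g$. Hence $|C_U|\le\mu$, and (3) holds for all distinct $U,U'\subseteq I_0$.

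We now contradict Lemma 8 for each class.

### 5.1 Depth-4 circuits

**Step 1: remove the products that have a factor with many variables in $I_0$.**

Put each element of $I_0$ independently and uniformly into one of three sets $Z,P,I$. Let $f'$ be obtained from $f$ by applying $\partial_P$ and setting the variables of $Z$ to zero. This operation acts separately on each factor $h_{ij}$.

Consider a monomial of $h_{ij}$. For each $u\in X_{ij}\cap I_0$, one of the three choices kills it: the choice $Z$ if the monomial contains $x_u$, and the choice $P$ if it does not. So the monomial survives with probability $(2/3)^{|X_{ij}\cap I_0|}$. There are at most $s$ monomials. Hence, with probability at least $9/10$, every factor with $|X_{ij}\cap I_0|>b$ becomes zero.

By Markov's inequality, $|Z\cup P|\ge5\nu/6$ has probability at most $4/5$. So we can fix a choice for which all those factors become zero and
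$$
|I|>\nu/6>\mu/12. \tag{5}
$$
By (4) and (5), $|I|>D/24\ge M$.

Put $F'(x)=f'(a+x)$. After discarding the products that became zero, $F'$ is a sum of at most $k$ products of variable-disjoint multilinear factors. The variable set $X_{ij}$ of each factor contains at most $b$ elements of $I$.

**Step 2: the least monomials survive.**

The polynomial $F'$ is $\partial_PF$ with $x_u=-a_u$ substituted for $u\in Z$. So for $U\subseteq I$,
$$
F'_U=\sum_{Z'\subseteq Z}\Bigl(\prod_{u\in Z'}(-a_u)\Bigr)F_{U\cup P\cup Z'} .
$$
Let $e$ be the weight of $g$. The least monomial of $F_{U\cup P\cup Z'}$ has weight $e-w(U\cup P\cup Z')$. Since all weights are positive, this is uniquely smallest for $Z'=Z$. The scalar multiplying that summand is nonzero, because $a$ has no zero coordinate.

Hence $F'_U\ne0$, and its least monomial is $z^{C_{U\cup P\cup Z}}$. So $F'$ and $I$ satisfy the hypotheses of Lemma 8.

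**Step 3: $F'$ is $(M,8p\mu)$-local on $I$.**

Let $A$ be a uniformly random $M$-element subset of $I$. Coefficient extraction acts separately on variable-disjoint factors. So for each $Y\subseteq I\setminus A$,
$$
(F')^{A,Y}=\sum_i\prod_jq_{ij},
$$
where $q_{ij}$ is multilinear and involves only those variables of $X_{ij}$ that are in $A$ or among $z$. Let $E_Y$ be the $K(z)$-span of
$$
x^{H'}\prod_{j\,:\,X_{ij}\cap(A\setminus H)\ne\emptyset}q_{ij},
$$
taken over all $i$ and all $H'\subseteq H\subseteq A$ with $|H|\le M/8$. Then
$$
\dim E_Y\le k\sum_{d\le M/8}\binom Md2^d\le k\,16^{M/8}\Bigl(1+\frac2{16}\Bigr)^M\le k\,(1.6)^M\le2^{M-1}.
$$
The last step uses $k(0.8)^M\le ke^{-M/128}\le1/8$. So this defines a random test.

Fix a set $V$ of at most $8p\mu$ of the variables $z$. By (5), $|V|\le96p|I|=|I|/(16b)$. For each remaining product $i$, let $B_i$ be the union of the sets $X_{ij}\cap I$ over those $j$ for which $X_{ij}$ meets $V$. Then
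$$
|B_i|\le b|V|\le|I|/16 .
$$
By Hoeffding's inequality, $|A\cap B_i|>M/8$ has probability at most $e^{-M/128}\le1/(8k)$. So with probability at least $7/8$, we have $|A\cap B_i|\le M/8$ for every $i$.

Assume this holds. Fix $Y$ and $i$, and put $H=A\cap B_i$. If $X_{ij}$ meets $A\setminus H$, then it does not meet $V$, so $\partial_V$ leaves $q_{ij}$ unchanged. After differentiation, the other factors multiply to a multilinear polynomial in the variables of $H$ with coefficients in $K[z]$. Hence $\partial_V\prod_jq_{ij}\in E_Y$.

Summing over $i$ proves locality, which contradicts Lemma 8.

### 5.2 Sums of ROABPs

Shifting preserves the width and order of a multilinear ROABP. So $F=G_1+\dots+G_c$, where each $G_i$ has width $W$ in some order $\pi_i$. We show that $F$ is $(M,8p\mu)$-local on $I_0$.

By (4), $\nu\ge\ell$. In each order $\pi_i$, fix $q=\lfloor\nu/\ell\rfloor\ge\nu/(2\ell)$ disjoint intervals, each containing exactly $\ell$ variables of $I_0$. For each $i$, pick $r$ of these intervals independently and uniformly, with repetition allowed. Let $A$ consist of the variables of $I_0$ in the picked intervals. Then $|A|\le cr\ell=M$.

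For an interval $J$ picked for $i$, let $N^{i,J}$ be the product of the matrices of $G_i$ along $J$. Let $E$ be the $K(z)$-span of the polynomials
$$
x^H\,N^{i,J}_{\alpha\beta},
$$
taken over all picked pairs $(i,J)$, all $H\subseteq A\setminus J$ and all $\alpha,\beta\in[W]$. Then
$$
\dim E\le crW^2\,2^{|A|-\ell}\le2^{|A|-1}.
$$
Taking $E_Y=E$ for every $Y$ defines a random test.

Fix a set $V$ of at most $8p\mu$ of the variables $z$. By (4),
$$
|V|\le16p\nu=\frac\nu{4\ell}\le\frac q2 .
$$
So in each order, $V$ meets at most half of the fixed intervals. With probability at least $1-c\,2^{-r}\ge7/8$, every $i$ has a picked interval $J$ disjoint from $V$.

For such an interval, write
$$
G_i=\sum_{\alpha,\beta}N^{i,J}_{\alpha\beta}R_{\alpha\beta},
$$
where the $R_{\alpha\beta}$ are multilinear in the variables outside $J$. Both $V$ and $I_0\setminus A$ are disjoint from $J$. So passing to $\partial_VG_i^{A,Y}$ changes only the $R_{\alpha\beta}$, and the result lies in $E$.

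Summing over $i$ proves locality, which contradicts Lemma 8. This completes the proof of Proposition 9. ∎

## 6. What remains open

These hitting sets have quasi-polynomial size, and we do not obtain polynomial size even at depth three. For constant $k$ at depth four, and for constant $c$, the bounds of [13] and [7] remain better than Theorems 2 and 3.

The argument does not reach depth five. Step 1 of Section 5.1 uses the sparsity of the factors, and I do not know a substitute for it when the factors are themselves depth-3 circuits.

## References

1. M. Agrawal, R. Gurjar, A. Korwar, N. Saxena. *Hitting-sets for low-distance multilinear depth-3.* arXiv preprint, December 2013.
2. M. Agrawal, R. Gurjar, A. Korwar, N. Saxena. *Hitting-sets for ROABP and sum of set-multilinear circuits.* SIAM J. Comput. 44 (2015).
3. M. Agrawal, C. Saha, N. Saxena. *Quasi-polynomial hitting-set for set-depth-Δ formulas.* STOC 2013; arXiv:1209.2333.
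4. R. Andrews, M. A. Forbes. *Ideals, determinants, and straightening: proving and using lower bounds for polynomial ideals.* STOC 2022.
5. S. Fenner, R. Gurjar, T. Thierauf. *Bipartite perfect matching is in quasi-NC.* STOC 2016.
6. D. Goel. *Deterministic exact matching in subexponential time.* arXiv:2612.04427, 2026.
7. R. Gurjar, A. Korwar, N. Saxena, T. Thierauf. *Deterministic identity testing for sum of read-once oblivious arithmetic branching programs.* CCC 2015; arXiv:1411.7341.
8. W. Hoeffding. *Probability inequalities for sums of bounded random variables.* J. Amer. Statist. Assoc. 58 (1963).
9. N. Kayal, C. Saha, R. Saptharishi. *A super-polynomial lower bound for regular arithmetic formulas.* STOC 2014.
10. N. Limaye, S. Srinivasan, S. Tavenas. *Superpolynomial lower bounds against low-depth algebraic circuits.* FOCS 2021.
11. N. Nisan, A. Wigderson. *Lower bounds on arithmetic circuits via partial derivatives.* Comput. Complexity 6 (1997).
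12. R. Oliveira, A. Shpilka, B. L. Volk. *Subexponential size hitting sets for bounded depth multilinear formulas.* CCC 2015; arXiv:1411.7492.
13. S. Saraf, I. Volkovich. *Black-box identity testing of depth-4 multilinear circuits.* Combinatorica 38 (2018).
14. A. Shpilka, I. Volkovich. *Read-once polynomial identity testing.* Comput. Complexity 24 (2015).
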